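\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prob}{Problem}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\title{Number of Hypersurfaces of General Type with a Rational Point over $\F_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Poonen and Voloch conjectured that a random hypersurface of degree $d>n+1$ in $\PP^n$ over $\mathbb Q$ has no rational point. We prove the analogous statement over $\F_q(t)$, for every $q$, whenever $d\ge n+19$ or $d\ge 2n+2$. At most $17$ degrees remain open in each dimension. In the same range, a positive proportion of hypersurfaces are everywhere locally soluble, and almost all of these violate the Hasse principle.
\end{abstract}

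\section{Introduction}

Fix a finite field $\F_q$ of characteristic $p$ and integers $n,d\ge2$. Let $\mathcal F(e)$ be the set of forms $F\in\F_q[t][X_0,\dots,X_n]$ of degree $d$ with $\deg_tF\le e$, and let $X_F\subset\PP^n$ be the hypersurface $F=0$. We are concerned with the following problem.

\begin{Prob}\label{P1}
Find the limit, as $e\to\infty$, of the proportion of $F\in\mathcal F(e)$ for which $X_F$ has a point over $\F_q(t)$.
\end{Prob}

Poonen and Voloch \cite[Conjecture 2.2]{PV} posed this problem over $\mathbb Q$. For $d\le n$ they conjectured that the limit is the proportion of everywhere locally soluble hypersurfaces. This was proved by Browning, Le Boudec and Sawin \cite{BLS} and, for cubic surfaces, by Browning and Zanoli \cite{BZ}.

For $d>n+1$ the conjectured limit is $0$. We know of no published proof for any such pair $(n,d)$, over $\mathbb Q$ or over $\F_q(t)$. The difficulty is that points of arbitrarily large height have to be excluded. Bhargava \cite{Bha} showed that the proportion of hyperelliptic curves over $\mathbb Q$ with a rational point tends to $0$ as the genus grows. Over complex function fields, Mourougane \cite{Mou} showed that rational points are not Zariski dense on general, sufficiently moving hypersurfaces of large degree. The corresponding description of curves of small genus on very general complex hypersurfaces is known for $d\ge(3n+2)/2$; see Clemens and Ran \cite{CR} and Coskun and Riedl \cite{CoR}.

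The following notation is used throughout. Put $m=n+1$, $k=\overline{\F}_q$ and $K=k(t)$. A point $x\in\PP^n(K)$ is always written with relatively prime coordinates $x_i\in k[t]$, and its {\em height} is $h(x)=\max_i\deg x_i$. The height $h(\Lambda)$ of a subspace $\Lambda\subset K^m$ is that of its Pl\"ucker point. For an integral curve $\Gamma\subset\PP^n_K$, let $S_\Gamma$ be its closure in $\PP^1_k\times\PP^n_k$, and let $h(\Gamma)$ be the self-intersection of $\OO_{\PP^n}(1)$ on the surface $S_\Gamma$. For $l\ge0$ and $\nu\ge1$, put
\begin{gather*}
W_x(l,\nu)=\{G(x):G\in k[t][X_0,\dots,X_n]\text{ a form of degree }l,\ \deg_tG<\nu\},\\
D_x(l,\nu)=\dim_kW_x(l,\nu).
\end{gather*}
A property holds for {\em almost all} $F\in\mathcal F(e)$ if the proportion of $F$ having it tends to $1$ as $e\to\infty$.

Our results are as follows.

\begin{Thm}\label{main}
Let $d\ge\min\{n+19,\,2n+2\}$. Then $X_F(K)=\emptyset$ for almost all $F\in\mathcal F(e)$. In particular, the limit in Problem~\ref{P1} is $0$.
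\end{Thm}

\begin{Cor}\label{hasse}
Let $d\ge\min\{n+19,\,2n+2\}$. Then $X_F$ has points over all completions of $\F_q(t)$ for a positive proportion of $F$, and almost all of these hypersurfaces violate the Hasse principle.
\end{Cor}

\noindent{\bf Note.} There is no condition on $q$ or $p$. We do not settle the degrees $n+2\le d<\min\{n+19,2n+2\}$, and we obtain no rate of convergence.

\medskip

In Section 2 we bound $D_x(d,\nu)$ from above for all points on almost all $X_F$. This is an arithmetic version of the deformation argument of Clemens \cite{Cle}, Ein \cite{Ein} and Voisin \cite{Voi}; attaching a linear space to the point follows the use of lines in \cite{CR,Voi}. Section 3 shows that when $D_x(d,\nu)$ is small, $x$ lies on a curve of small degree and height. By Section 4, such a curve carries a point of smaller height. Section 5 combines these facts. One technical ingredient, Lemma~\ref{key}, is proved in Appendix A.

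Finally we recall two tools.

\smallskip

{\em Kneser's theorem for fields} (Hou, Leung and Xiang \cite{HLX}; Bachoc, Serra and Z\'emor \cite{BSZ} without separability). Let $A,B$ be nonzero subspaces of a finite extension of a field $K_1$, and let $AB$ be the span of the products. If $\{z:zAB\subset AB\}=K_1$, then $\dim AB\ge\dim A+\dim B-1$.

\smallskip

{\em The theorems of Macaulay and Gotzmann} (\cite[\S\S4.2, 4.3]{BH}). Let $J$ be a homogeneous ideal in a polynomial ring over a field, and let $\kappa_l$ be the codimension of $J_l$. If $\kappa_l\le l$, then $\kappa_{l+1}\le\kappa_l$. If moreover $\kappa_{l+1}=\kappa_l>0$, then $J_l$ consists of all forms of degree $l$ vanishing on some finite subscheme of length $\kappa_l$. Green \cite{Gre} used these theorems in a similar way for Noether--Lefschetz loci.

\section{Upper bound for $D_x(d,\nu)$}

\subsection{Tangent vectors at a positive proportion of solutions}

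Suppose that a system of equations is soluble for a positive proportion of the values of $r$ parameters. The next lemma says that some solution has about as many tangent vectors as if it moved in an $r$-dimensional family.

\begin{Lem}\label{key}
Fix $1\le r\le M_0$ and $\epsilon>0$. For each $e$ in an infinite set, let $\Sigma_e\subset k[t]^{M_0}$, and let $\mathcal G_e$ be a set of polynomials over $K$ that vanish on $\Sigma_e$, with degrees bounded independently of $e$. Assume that the first $r$ coordinates map $\Sigma_e$ injectively into the set of $r$-tuples of polynomials over $\F_q$ of degree $<B_e$, where $B_e\to\infty$ and $|\Sigma_e|\gg q^{rB_e}$.

Attach to each $y\in\Sigma_e$ nonnegative integers $b_1,\dots,b_{M_0},\nu,H$ with $b_i\ge\deg y_i$ and $H\ge\max\{B_e,\nu,b_1,\dots,b_{M_0}\}$. Then for infinitely many $e$ there is a $y\in\Sigma_e$ with
\[
\dim_k\{v\in k[t]^{M_0}:\deg v_i\le b_i+\nu,\ \nabla G(y)\cdot v=0\text{ for all }G\in\mathcal G_e\}\ge r\nu-\epsilon H.
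\]
\end{Lem}

No upper bound on $H$ in terms of $e$ is assumed. The proof is in Appendix A.

\subsection{Points on almost all hypersurfaces}

\begin{Thm}\label{upper}
Almost all $F\in\mathcal F(e)$ have the following property. Let $x\in X_F(K)$ have height $h$, let $\Lambda\subset K^m$ be a subspace containing $x$, of dimension $c$ and height $\eta\le h$, and let $0\le\nu\le5h$. Then $e\le(2m+1)h$ and
\begin{equation}\label{U}
D_x(d,e+1+\nu)\le ch+n\eta+cm\nu+\frac h{10}.
\end{equation}
\end{Thm}

\noindent{\bf Note.} For $\Lambda=Kx$ the right side of \eqref{U} is $m(h+\nu)+h/10$.

\begin{proof}
Put $\epsilon=1/(20m+20)$. It suffices to prove \eqref{U} with $\epsilon(e+h)$ in place of $h/10$. Indeed, the case $c=1$, $\nu=0$ then gives $e+1\le mh+\epsilon(e+h)$. Hence $e\le(2m+1)h$ and $\epsilon(e+h)\le h/10$.

Suppose that the modified inequality fails, with a fixed $c$, for a proportion $\gg1$ of the forms and infinitely many $e$. Choose one offending triple $(x,\Lambda,\nu)$ for each such $F$. Fix an integer $J>3m^2/\epsilon$, put $B=\lfloor e/J\rfloor$ and $B_e=\lfloor\sqrt e\rfloor$, and write
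\[
F=F_0+\sum_{j=0}^{J-1}t^{jB}f_j,\qquad \deg_tf_j<B_e,
\]
where $F_0$ involves only the remaining powers of $t$. By averaging, we can fix $F_0$ so that a proportion $\gg1$ of the tuples $f=(f_j)$ give offending forms.

Let $w$ be the primitive Pl\"ucker vector of $\Lambda$; it is omitted if $c=1$. Let $\Sigma_e$ consist of the resulting points $(f,x,w)$, with $r=J\binom{n+d}n$. Let $\mathcal G_e$ consist of the equation $F_0(x)+\sum t^{jB}f_j(x)=0$ and generators of the ideal of the flag variety $\mathrm{Fl}=\{x\in\Lambda\}$. Give $f,x,w$ the degree bounds $B_e,h,\eta$. We apply Lemma~\ref{key} with $H=5(e+h)$, with $\epsilon/15$ in place of $\epsilon$, and with
\[
\nu^*=\nu+e-(J-1)B,\qquad B\le\nu^*\le\nu+e/J+J,
\]
in place of $\nu$. Let $(f,x,w)$ be the point that it provides.

Let $\mathcal T$ be the space of pairs $(\dot x,\dot w)$ of degrees at most $h+\nu^*$ and $\eta+\nu^*$ that are tangent at $(x,w)$ to the cone over $\mathrm{Fl}$. If $c=1$, then $\dim\mathcal T=m(h+\nu^*+1)$. If $c\ge2$, then $\mathcal T=H^0(\PP^1,\widehat T(\nu^*))$, where $\widehat T$ is an extension of the pullback of $T_{\mathrm{Fl}}$ by $\OO^2$. This pullback is globally generated and has graded pieces $\mathrm{Hom}(x,\Lambda/x)$ and $\mathrm{Hom}(\Lambda,\OO^m/\Lambda)$, of degrees $ch-\eta$ and $m\eta$. The rank of $\widehat T$ is $c(m-c)+c+1\le cm$. So in both cases
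\[
\dim\mathcal T\le ch+n\eta+cm(\nu^*+1).
\]

Consider the linear map
\[
(\dot f,\dot x,\dot w)\longmapsto\sum_jt^{jB}\dot f_j(x)+\nabla F(x)\cdot\dot x,
\]
where $\deg_t\dot f_j\le B_e+\nu^*$ and $(\dot x,\dot w)\in\mathcal T$. Its image contains $W_x(d,e+1+\nu)$ because $\nu^*\ge B$. Its kernel has dimension at least $r\nu^*-\epsilon(e+h)/3$ by Lemma~\ref{key}. Thus
\[
\begin{split}
D_x(d,e+1+\nu)&\le\dim\mathcal T+r(B_e+1)+\tfrac\epsilon3(e+h)\\
&\le ch+n\eta+cm\nu+\tfrac{2\epsilon}3(e+h)+O(\sqrt e).
\end{split}
\]
For large $e$ this contradicts the choice of $(x,\Lambda,\nu)$.
\end{proof}

\section{Points at which $D_x(d,\nu)$ is small}

In this section $x\in\PP^n(K)$ is any point of height $h\ge1$. After a general change of coordinates over $k$, the polynomials $x_0,x_1$ are relatively prime of degree $h$. Put $u=x_1/x_0$ and $K_0=k(u)$, so that $[K:K_0]=h$, and let
\[
g(l,\nu)=\dim_{K_0}K_0W_x(l,\nu).
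\]
This function is nondecreasing in both variables. It equals $h$ when $\nu\ge h$, since $K=K_0(t)$.

\subsection{Lower bound for $D_x(d,\nu)$}

The kernel of the surjection $\OO^m\to\OO(h)$ on $\PP^1$ defined by $x$ is $\bigoplus_{i=1}^n\OO(-a_i)$, with $a_i\ge0$ and $\sum a_i=h$. For an integer $\theta\ge1$, put
\[
E(\theta)=\sum_{i=1}^n\min\{a_i,\theta\}.
\]

\begin{Lem}\label{lower}
\begin{itemize}
\item[(i)] $D_x(d,\nu)\ge\nu+\sum_{l=1}^dg(l,\nu)$.
\item[(ii)] If $\nu>l\theta$, then $g(l,\nu)\ge\min\{h,\,lE(\theta)\}$.
\end{itemize}
\end{Lem}

\begin{proof}
The map $u:\PP^1\to\PP^1$ is finite and flat. So for general $\lambda\in k$, the image of $W_x(l,\nu)$ in $k[t]/(x_1-\lambda x_0)$ has dimension $g(l,\nu)$. The kernel contains $(x_1-\lambda x_0)W_x(l-1,\nu)$. Since $D_x(0,\nu)=\nu$, this proves (i).

For $l=1$ and $\nu=\theta$, the kernel has dimension at most $\theta$ by degree considerations. Also
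\[
D_x(1,\theta)=m\theta-\sum_i\max\{\theta-a_i,0\}=\theta+E(\theta).
\]
Hence $g(1,\theta)\ge E(\theta)$.

Let $A\subset K_0W_x(l,\nu)$ be the product of $l$ copies of $K_0W_x(1,\theta)$ and $l$ copies of $K_0+K_0t$. Let $K_1$ be the field $\{z:zA\subset A\}$. If $K_1=K$, then $A=K$. Otherwise $t\notin K_1$. Replace each factor by its $K_1$-span. Every partial product then has stabilizer $K_1$, so Kneser's theorem gives
\[
\dim_{K_1}A\ge l\dim_{K_1}K_1W_x(1,\theta)+2l-(2l-1).
\]
Therefore $\dim_{K_0}A\ge l\,g(1,\theta)$, which proves (ii).
\end{proof}

\subsection{A curve through the point}

\begin{Thm}\label{curve}
Assume that $\nu\ge2h/d$ and $D_x(d,\nu)\le dh/5$. Let $I$ be the $K$-span of the forms $G$ over $k[t]$ of degree $d$ with $\deg_tG<\nu$ and $G(x)=0$. Then $x$ lies on a geometrically integral curve $\Gamma\subset V(I)$, defined over $K$, with
\[
\deg\Gamma\le d/5\qquad\text{and}\qquad h(\Gamma)<h/d.
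\]
\end{Thm}

\begin{proof}
Choose monomials of degree $d$ that form a basis modulo $I$. Their products with $1,\dots,t^{\nu-1}$ have $k$-independent values at $x$. Hence $I$ has codimension at most $D_x(d,\nu)/\nu\le d^2/10<\binom{d+2}2$, and so $\dim V(I)\le1$. We take the general coordinates so that $X_0=X_1=0$ meets $S_\Gamma$ in a finite set for every curve component $\Gamma$ of $V(I)$.

\medskip

{\bf Step 1.} {\em Relations over $K_0$.}
Let $L=\lceil d/2\rceil$. By Lemma~\ref{lower}(i),
\begin{equation}\label{gsmall}
g(l,\nu)\le\frac{D_x(d,\nu)}{d-L+1}\le\frac{2h}5\qquad\text{for }l\le L.
\end{equation}
Let $\Pi\subset\PP^n_{K_0}$ be the hyperplane $X_1=uX_0$, let $P_l$ be the space of forms of degree $l$ on $\Pi$, and let $T$ be an indeterminate. Evaluation at $(T,X)=(t,x)$ maps $P_l[T]$ onto $K$, which is a simple $K_0[T]$-module of dimension $h$.

Choose a reduced basis of the kernel. Its degrees $b_i$ in $T$ have sum $h$, and $g(l,\nu)=\sum\min\{b_i,\nu\}$. Let $R_l$ be the submodule generated by the basis elements with $b_i<\nu$, or equivalently by all elements of the kernel of degree $<\nu$. Let $\kappa_l$ be its corank. Then
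\begin{equation}\label{gsplit}
g(l,\nu)=\kappa_l\nu+\delta_l,\qquad\delta_l=\sum_{b_i<\nu}b_i.
\end{equation}
For $l\le L$, \eqref{gsmall} gives $\delta_l<h$ and $1\le\kappa_l\le d/5$. The torsion of $P_l[T]/R_l$ has dimension at most $\delta_l$, as the maximal minors show. It embeds in $K$, since $R_l$ is a direct summand of the kernel. It is therefore zero, i.e., $R_l$ is saturated.

The spaces $K_0(T)R_l$ form a homogeneous ideal. By Macaulay's theorem, $\kappa_l$ is nonincreasing for $\lfloor d/5\rfloor\le l\le L$. This range contains more than $d/5$ indices, so two consecutive values agree. From now on $l$ is the largest index $<L$ with $\kappa_l=\kappa_{l+1}$, and $\kappa=\kappa_l$. Then $\kappa\ge\kappa_L+L-l-1\ge L-l$, so
\begin{equation}\label{gap}
l-\kappa\ge L-2\kappa>0.
\end{equation}
By Gotzmann's theorem, $K_0(T)R_l$ is the space of forms of degree $l$ vanishing on a subscheme of $\Pi_{K_0(T)}$ of length $\kappa$. Its closure $\mathcal Z\subset\PP^1_{K_0}\times\Pi$ is finite and flat of degree $\kappa$ under the projection $\pi$ to $\PP^1_{K_0}$.

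\medskip

{\bf Step 2.} {\em The degree of $\mathcal Z$.}
Let $j\ge\kappa$. A scheme of length at most $\kappa$ imposes independent conditions on forms of degree $j$, and it is cut out by such forms. Hence
\begin{equation}\label{onto}
P_j\otimes\OO\longrightarrow\pi_*\OO_{\mathcal Z}(j)\quad\text{is surjective},
\end{equation}
and the same holds for each reduced component of $\mathcal Z$. For $j=l$, the kernel over the affine line is $R_l$, since $R_l$ is saturated. So $R_l$ cuts out $\mathcal Z$ in every fiber over the affine line. It follows that $\mathcal Z$ contains the closed point $\xi=(t,x)$, which has degree $h$ over $K_0$.

Let $\mathcal C$ be a reduced irreducible component through $\xi$. Let $\kappa'\le\kappa$ be its degree over $\PP^1$, and let $\gamma=\deg\OO_{\mathcal C}(1)$. By \eqref{onto}, $\deg\pi_*\OO_{\mathcal Z}(\kappa)\ge0$ and $\deg\pi_*\OO_{\mathcal Z}(l)\le\delta_l$. By Riemann--Roch these degrees differ by $(l-\kappa)\deg\OO_{\mathcal Z}(1)$. Thus $(l-\kappa)\gamma\le\delta_l$.

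Put $z=\kappa\nu/h\le2/5$, and note that $2\kappa\le zd$. From \eqref{gsmall}--\eqref{gap},
\begin{equation}\label{bezout}
\frac{d\gamma+\kappa\nu}h\le\frac{2/5-z}{1/2-z}+z=1-\frac1{5(1-2z)}+z<1,
\end{equation}
because $5z(1-2z)\le5/8$. In particular $\gamma<h/d$.

\medskip

{\bf Step 3.} {\em The curve $\Gamma$.}
Each of the generators $G$ of $I$ gives a section of a line bundle on $\mathcal C$ of degree at most $d\gamma+\kappa\nu$. This section vanishes at $\xi$, so it is zero by \eqref{bezout}.

Away from $X_0=0$, the scheme $\PP^1_{K_0}\times\Pi$ is the generic fiber of the function $X_1/X_0$ on $\PP^1_k\times\PP^n_k$. So the closure of the image of $\mathcal C$ is a surface $S_\Gamma$, where $\Gamma$ is a curve component of $V(I)$ through $x$. By the choice of coordinates, $\mathcal C$ is, as a cycle, the generic member of the pencil $\langle X_0,X_1\rangle$ on $S_\Gamma$. Hence $\deg\Gamma=\kappa'$ and $h(\Gamma)=\gamma$.

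Finally, \eqref{onto} gives $\chi(\OO_{\mathcal C})=\chi(\OO_{\mathcal C}(\kappa))-\kappa\gamma\ge\kappa'-\kappa\gamma$, while the normalization $\widetilde{\mathcal C}$ has $\chi\le h^0\le\kappa'$. Thus $\OO_{\widetilde{\mathcal C}}/\OO_{\mathcal C}$ has dimension at most $\kappa\gamma<h$ over $K_0$, and $\xi$ is not in its support. So $\OO_{\Gamma,x}=\OO_{\mathcal C,\xi}$ is regular. An integral curve with a regular rational point is geometrically integral.
\end{proof}

\section{Curves of small degree}

A {\em rational normal curve} is an integral curve whose degree equals the dimension of its span. Lines are included.

\begin{Lem}\label{rnc}
Let $d\ge n+19$. For almost all $F\in\mathcal F(e)$, every integral curve of degree at most $d/5$ on $X_F$ over $\overline K$ is a rational normal curve.
\end{Lem}

\begin{proof}
Consider integral curves $\Gamma$ of degree $\kappa\le d/5$ that span a $\PP^r$, where $s=\kappa-r\ge1$; then $r\ge2$. A general hyperplane section of $\Gamma$ consists of $\kappa$ distinct points spanning a $\PP^{r-1}$. Their Hilbert function increases strictly until it reaches $\kappa$. So for $l\ge s$, the curve $\Gamma$ imposes at least
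\[
1+\sum_{i=1}^l\min\{\kappa,r+i-1\}=1+\kappa l-\binom{s+1}2
\]
conditions on forms of degree $l$. In particular, its arithmetic genus is at most $\binom{s+1}2$.

The normalization of $\Gamma$, together with its line bundle, therefore depends on at most $4\binom{s+1}2$ parameters. That bundle has at most $\kappa+1$ independent sections. So the linear series adds at most $(r+1)s$ parameters, and the map to $\PP^n$ at most $(r+1)m$. For $l=d$, the conditions outnumber the parameters by at least
\[
\begin{split}
&1+\kappa d-\tfrac52s(s+1)-(r+1)(s+m)\\
=\,&(s-1)\bigl(d-\tfrac52(s+2)-r-1\bigr)+(r+1)(d-m-1)-4.
\end{split}
\]
This is positive, since $\frac52(s+2)+r+1\le\frac52\kappa+3\le d$. The forms whose hypersurface contains such a curve thus form a constructible set, defined over $\F_p$, that is not dense. A fixed nonzero polynomial vanishes on a proportion $O(q^{-e})$ of $\mathcal F(e)$.
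\end{proof}

\begin{Lem}\label{small}
Let $\Gamma\subset\PP^n_K$ be a curve that becomes a rational normal curve over $\overline K$. Then $\Gamma$ has a $K$-point of height at most $\frac32h(\Gamma)$.
\end{Lem}

\begin{proof}
Let $\kappa=\deg\Gamma$, let $S$ be a resolution of $S_\Gamma$, and let $\mathcal L$ be the pullback of $\OO_{\PP^n}(1)$. The fibration $\pi:S\to\PP^1$ has smooth generic fiber of genus $0$, so $R^1\pi_*\OO_S=0$. As $\mathcal L$ is globally generated, $R^1\pi_*\mathcal L=0$. The bundle $\pi_*\mathcal L$ has rank $\kappa+1$ and is generically generated by the coordinates. Hence $\chi(\mathcal L)\ge\kappa+1$.

A fiber has canonical degree $-2$. So the multiplicities of the $(-1)$-curves in a singular fiber add up to at least $2$, and one of these curves has $\mathcal L$-degree at most $\kappa/2$. Contract it and push $\mathcal L$ forward; the class stays nef. Continuing, we reach a Hirzebruch surface with a nef class $\mathcal L_0$ such that $\mathcal L=\mathcal L_0-\sum\mu_iE_i$. Here the $E_i$ are the total transforms of the exceptional curves, and $0\le\mu_i\le\kappa/2$.

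Let $\sigma$ be a minimal section, with $\sigma^2=-a\le0$. Write $\mathcal L_0=\kappa\sigma+bf$, where $f$ is a fiber, and put $\lambda=b-a\kappa/2$. Then $\mathcal L_0^2=2\kappa\lambda$, $\chi(\mathcal L_0)=(\kappa+1)(\lambda+1)$ and $\mathcal L_0\cdot\sigma\le\lambda$. The bound on $\chi(\mathcal L)$ says that $\sum\mu_i(\mu_i+1)\le2(\kappa+1)\lambda$. Therefore
\[
h(\Gamma)=2\kappa\lambda-\sum\mu_i^2\ge2\kappa\lambda-\frac\kappa{\kappa+2}\sum\mu_i(\mu_i+1)\ge\frac{2\kappa\lambda}{\kappa+2}\ge\frac{2\lambda}3.
\]
The strict transform of $\sigma$ is a point of $\Gamma(K)$ of height at most $\lambda$.
\end{proof}

\section{The number of hypersurfaces with a point}

\subsection{Rational points}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $e$ be large. Let $F$ have the property in Theorem~\ref{upper} and, if $d\ge n+19$, the property in Lemma~\ref{rnc}. Suppose that $X_F(K)\ne\emptyset$, and choose $x\in X_F(K)$ of minimal height $h$. Since $e\le(2m+1)h$, the height $h$ is large.

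\medskip

{\bf Case 1.} Assume that $d\ge2n+2=2m$. Lemma~\ref{lower}(i) gives $D_x(d,e+1+h)\ge(d+1)h$. But \eqref{U} with $c=1$ and $\nu=h$ bounds this number by $2mh+h/10$, a contradiction.

\medskip

{\bf Case 2.} Assume that $d\ge n+19=m+18$. Put $\theta=\lceil3h/m\rceil\le h$. We claim that
\begin{equation}\label{Esmall}
E(\theta)<h/5.
\end{equation}
Otherwise Lemma~\ref{lower} gives
\[
D_x(d,e+1+5\theta)\ge h\sum_{l=1}^d\min\{1,l/5\}=(d-2)h\ge(m+16)h,
\]
whereas \eqref{U} with $c=1$ gives the upper bound $(m+15.1)h+5m$. This proves \eqref{Esmall}.

Let $\Lambda$ be the subspace on which the linear forms in $\bigoplus_{a_i\le\theta}\OO(-a_i)$ vanish. It contains $x$, and its dimension and height are
\[
c=1+|\{i:a_i>\theta\}|,\qquad\eta=\sum_{a_i\le\theta}a_i.
\]
Thus $E(\theta)=(c-1)\theta+\eta$. Put $\nu=\lceil2h/d\rceil$, so that $m\nu\le2h$. By \eqref{U} and \eqref{Esmall},
\[
D_x(d,e+1+\nu)\le3ch+n\eta+\frac h{10}\le3.1h+mE(\theta)<\frac{(m+16)h}5\le\frac{dh}5.
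\]
Apply Theorem~\ref{curve} with $e+1+\nu$ in place of $\nu$. Since $F\in I$, we get a geometrically integral curve $\Gamma\subset X_F$ with $\deg\Gamma\le d/5$ and $h(\Gamma)<h/d$. By Lemmas~\ref{rnc} and \ref{small}, $\Gamma$ has a $K$-point of height less than $3h/(2d)<h$. This contradicts the choice of $x$.
\end{proof}

\subsection{Local points}

\begin{proof}[Proof of Corollary~\ref{hasse}]
Only local solubility remains, and we follow the argument over $\mathbb Q$ in \cite[Theorem 3.6]{PV}. The forms that are not absolutely irreducible have codimension at least $2$. So they are common zeros of two relatively prime polynomials $f,g$ over $\F_q$.

At each prime $v$ of sufficiently large norm, require that $v\nmid\gcd(f(F),g(F))$. This has probability $1-O(|v|^{-2})$, and by the Lang--Weil estimate it gives a smooth rational point on the reduction. At the finitely many other places, require a smooth rational point on the reduction (of $t^{-e}F$, at infinity). This has positive probability. All these points lift by Hensel's lemma.

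For large $e$, any fixed finite set of these conditions is independent. By \cite[Lemma 5.1]{Poo}, the upper density of those $F$ for which $f(F)$ and $g(F)$ have a common prime factor of norm at least $M$ tends to $0$ as $M\to\infty$. So all the conditions hold with density equal to the product of their probabilities, which is positive.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{key}}

We construct an auxiliary differential polynomial by Siegel's method. The weights are those of Green and Griffiths \cite{GG}, and the concentration in Lemma~\ref{good} is an elementary form of Demailly's probabilistic estimate \cite{Dem}. For jet spaces in characteristic $p$, see Buium and Voloch \cite{BV}. All derivatives are Hasse derivatives. Two lemmas come first.

\begin{Lem}\label{mult}
Let $0\ne P\in\Bbbk[V_1,\dots,V_N]$, where $\Bbbk$ is a field, and let $\mu$ be its leading exponent for the lexicographic order with $V_N>\dots>V_1$. Let $\xi$ be a point over an extension of $\Bbbk$. The multiplicity of $P$ at $\xi$ is at most the sum of $\mu_j$ over those $j$ for which $\xi_j$ is algebraic over $\Bbbk(\xi_1,\dots,\xi_{j-1})$.
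\end{Lem}

\begin{proof}
Apply induction to the coefficient of $V_N^{\mu_N}$. It gives a derivative $\partial$ in the earlier variables, of the permitted order, such that $\partial P(\xi_1,\dots,\xi_{N-1},V_N)$ is nonzero of degree $\mu_N$. This polynomial has multiplicity at most $\mu_N$ at $\xi_N$, and multiplicity $0$ if $\xi_N$ is transcendental.
\end{proof}

Fix $M\ge1$ and $0<\epsilon_1<1$. Let $R$ be a large integer and put $\rho=R\log R$. An {\em exponent} is a tuple $\mu=(\mu_0,(\mu_{ij}))$ of nonnegative integers, where $1\le i\le M$ and $1\le j<R$. The sum of its entries is $|\mu|$, and its {\em weight} is $\mu_0+\sum j\mu_{ij}$. Call $\mu$ {\em good} if
\begin{equation}\label{gooddef}
\Bigl|\sum_j\mu_{ij}-\rho\Bigr|\le\epsilon_1\rho\quad\text{and}\quad\sum_jj\mu_{ij}^2\le3R\rho\qquad\text{for every }i,
\end{equation}
and {\em bad} otherwise.

\begin{Lem}\label{good}
Let $\epsilon_2>0$. For every large $R$ there is a $w$ such that
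\[
\sum_{\mu\text{ bad of weight }w}(1+|\mu|/\rho)^{M+1}<\epsilon_2\,|\{\mu\text{ good of weight }w\}|.
\]
\end{Lem}

\begin{proof}
Put $\mu_0=\lfloor RU_0\rfloor$ and $\mu_{ij}=\lfloor RU_{ij}/j\rfloor$, where the $U$'s are independent exponential random variables of mean $1$. The probability of an exponent depends only on its weight. The sums $\sum_jU_{ij}/j$ and $\sum_jU_{ij}^2/j$ have means $\log R+O(1)$ and $2\log R+O(1)$, and bounded variances. So $\mu$ is good with probability tending to $1$.

By Minkowski's inequality, each moment of $|\mu|/\rho$ is bounded. By Cauchy--Schwarz, the bad exponents contribute $o(1)$ to the expectation of $(1+|\mu|/\rho)^{M+1}$. The assertion follows by averaging over the weight.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
Assume $\epsilon<1$, and define $\delta$ by $\sqrt{6p\delta M_0}=\epsilon/2$. A {\em large subfamily} consists of subsets $\Sigma'_e\subset\Sigma_e$, for infinitely many $e$, with $|\Sigma'_e|\gg|\Sigma_e|$. ``Bounded'' means bounded independently of $e$.

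\medskip

{\bf Step 1.} {\em A minimal variety.}
Let $Q$ be a power of $p$. Write $y_i=\sum_{l<Q}t^ly_{il}$ with $y_{il}\in k[t^Q]$, and put $y^{[Q]}=(y_{il})$. Call $(Q,a)$ {\em admissible} if, for some large subfamily, the points $y^{[Q]}$ lie on irreducible varieties $\mathcal Y_e\subset\mathbb A^{M_0Q}_{\overline K}$ of dimension $a$ and bounded degree.

The first $rQ$ coordinates of these points fill a positive proportion of a product of sets whose sizes tend to infinity. They cannot lie on a hypersurface of bounded degree, so $a\ge rQ$. Let $\alpha$ be the infimum of $a/Q$ over admissible pairs. Fix such a pair, with its subfamily, so that
\[
a\le(\alpha+\delta)Q
\]
and $a$ is minimal for this $Q$. Minimality and B\'ezout's theorem give the following.

\smallskip

$(*)$ Polynomials of bounded degree that are nonzero on $\mathcal Y_e$ vanish at only $o(|\Sigma'_e|)$ of the points $y^{[Q]}$.

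\smallskip

Put $s=t^Q$, $M=M_0Q$ and $c=M-a$, and call the coordinates $Y_1,\dots,Y_M$. Let $H_e$ be a median of $H$ on $\Sigma'_e$. The ideal of $\mathcal Y_e$ is generated in bounded degree. By $(*)$, membership in that degree is tested by the points with $H\le H_e$. So, by Cramer's rule, the ideal has generators in $k[s][Y]$ of bounded degree in $Y$ and degree $O(H_e)$ in $s$.

Choose $\phi_1,\dots,\phi_c$ among these generators, and $\phi_{c+1},\dots,\phi_M$ among the coordinates, so that $\Delta=\det(\partial\phi_i/\partial Y_j)$ is nonzero on $\mathcal Y_e$. Now discard the points with $H<H_e$. The subfamily remains large.

All implied constants below depend only on the choices made so far. We take $\epsilon_1$ small in terms of these choices, then $\epsilon_2$ small, and then a power $R$ of $p$ and a weight $w$ as in Lemma~\ref{good}. Finally $e$ is large.

\medskip

{\bf Step 2.} {\em The auxiliary polynomial.}
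Introduce a variable $\sigma$ of weight $1$ and variables $Y_{ij}$ of weight $j$, for $1\le j<R$. Define $V_{ij}$ by
\[
\phi_i\Bigl(s+\sigma z,\ \bigl(Y_l+\sum_jY_{lj}z^j\bigr)_l\Bigr)\equiv\phi_i(s,Y)+\sum_jV_{ij}z^j\pmod{z^R}.
\]
Over $k[s][Y][1/\Delta]$, passing from $(\sigma,Y_{ij})$ to $(\sigma,V_{ij})$ is an invertible change of variables that preserves weights. Write $\mathbf Y^\mu$ and $\mathbf V^\mu$ for the monomials in the two systems.

Consider the formal inverse of the map $(s,Y)\mapsto(s,\phi)$. Each of its coefficients of degree $j$ is a sum of products of at most $2j-1$ entries of the inverse Jacobian and at most $j-1$ Taylor coefficients of $\phi$; this follows by induction on $j$. Hence
\begin{equation}\label{expand}
\mathbf Y^{\mu'}=\sum_\mu\Delta^{-2|\mu|}C_{\mu'\mu}\mathbf V^\mu,\qquad
\deg_YC_{\mu'\mu}=O(|\mu|),\quad\deg_sC_{\mu'\mu}=O(|\mu|H_e),
\end{equation}
with $C_{\mu'\mu}\in k[s][Y]$. The constants do not depend on $R$.

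We seek $P=\sum p_\mu\mathbf Y^\mu$, summed over good $\mu$ of weight $w$, with
\[
p_\mu\in k[s][Y],\qquad\deg_Yp_\mu\le\epsilon_1\rho,\qquad\deg_sp_\mu\le\epsilon_1\rho H_e,
\]
such that no bad $\mathbf V^\mu$ occurs in $P$. Each good exponent supplies at least $(\epsilon_1\rho)^{M+1}H_e/M!$ unknowns over $k$. By \eqref{expand}, each bad exponent imposes $O((\rho+|\mu|)^{M+1}H_e)$ linear equations. By Lemma~\ref{good}, there is a nonzero solution.

Write $P=\sum q_\mu\mathbf V^\mu$. Let $\partial$ be a derivative in $Y$ of least order such that some $\partial p_\mu$ is nonzero on $\mathcal Y_e$. All derivatives of lower order of the $q_\mu$ vanish on $\mathcal Y_e$ where $\Delta\ne0$. Hence $\partial P=\sum(\partial q_\mu)\mathbf V^\mu$ there. Replace $P$ by $\partial P$ and put $\sigma=1$; by homogeneity this causes no cancellation. Now $P$ is nonzero over the generic point of $\mathcal Y_e$, and it is a combination of good $\mathbf V^\mu$ over every point of $\mathcal Y_e$ with $\Delta\ne0$. The degree bounds still hold.

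\medskip

{\bf Step 3.} {\em The multiplicity of $P$.}
For $y\in\Sigma'_e$, let $\xi_{ij}$ be the $j$th derivative with respect to $s$ of the $i$th coordinate of $y^{[Q]}$. Then $V_{ij}$ vanishes at $(y^{[Q]},\xi)$ for $i\le c$. For each power $R'\le R$ of $p$, the vector $(y^{[Q]},(\xi_{ij})_{j<R'})$ is the image of $y^{[QR']}$ under a fixed invertible $K$-linear map.

Pass to a large subfamily for which the points $(y^{[Q]},\xi)$ lie on irreducible varieties $\mathcal Z_e$ of bounded degree and least possible dimension. Then $(*)$ holds for $\mathcal Z_e$. In particular, $\mathcal Z_e$ maps dominantly to $\mathcal Y_e$, and $V_{ij}=0$ on $\mathcal Z_e$ for $i\le c$.

Order the $V_{ij}$ by increasing $j$. Let $\mathcal S$ be the set of $(i,j)$ with $i>c$ for which $V_{ij}$, as a function on $\mathcal Z_e$, is algebraic over $\overline K(\mathcal Y_e)$ and the earlier variables. By the definition of $\alpha$, the projection of $\mathcal Z_e$ to the coordinates of order $<R'$ has dimension at least $\alpha QR'\ge(a-\delta Q)R'$. So at most $\delta QR'$ elements of $\mathcal S$ have $j<R'$, and for each $X\ge1$ at most $p\delta QX$ have $j\le X$. Partial summation gives $\sum_{\mathcal S}1/j\le2p\delta Q\log R$. For good $\mu$, Cauchy--Schwarz and \eqref{gooddef} yield
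\[
\sum_{\mathcal S}\mu_{ij}\le(2p\delta Q\log R)^{1/2}(3MR\rho)^{1/2}=\frac\epsilon2Q\rho.
\]
Apply Lemma~\ref{mult} at the generic point of $\mathcal Z_e$, and then $(*)$. We find a $y$ with $\Delta(y^{[Q]})\ne0$ such that $P(y^{[Q]},\cdot)$ has multiplicity $\omega$ at $\xi$, where
\begin{equation}\label{omega}
\omega\le c(1+\epsilon_1)\rho+\frac\epsilon2Q\rho.
\end{equation}
We show that this $y$ has the required property.

\medskip

{\bf Step 4.} {\em The tangent bundle at $y$.}
On the projective $s$-line put $\mathcal E=\bigoplus_{i=1}^M\OO(b'_i)$, where $b'_i=\lfloor b_l/Q\rfloor$ if $Y_i$ comes from the coordinate $y_l$. Let $\mathcal T\subset\mathcal E$ be the subbundle whose generic fiber is the tangent space of $\mathcal Y_e$ at the smooth point $y^{[Q]}$. It is the common kernel of $d\phi_1,\dots,d\phi_c$. Write
\[
\mathcal N=\mathcal E/\mathcal T=\bigoplus_{i\le c}\OO(\tau_i),\qquad\mathcal T=\bigoplus_{i>c}\OO(\tau_i).
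\]
The bundle $\mathcal N$ embeds in a sum of line bundles of degree $O(H)$, and so does $\mathcal T$. Since $\sum\tau_i=\deg\mathcal E\ge0$, we get $|\tau_i|=O(H)$ for all $i$.

Expand $P(y^{[Q]},\xi+\zeta)$ in $\zeta=(\zeta_{ij})$. Take the part of total degree $\omega$, and let $\Psi\ne0$ be its component of highest weight. For each $i$, the degree of $P$ in $Y_i,Y_{i1},Y_{i2},\dots$ is at most $(1+2\epsilon_1)\rho$. So a monomial of $\Psi$ of degree $\beta_i$ in $(\zeta_{ij})_j$ has a coefficient in $k[s]$ of degree at most $\lambda-\sum\beta_ib'_i$, where
\[
\lambda=\lfloor\epsilon_1\rho H+(1+2\epsilon_1)\rho\deg\mathcal E\rfloor.
\]
This says that $\Psi$ is a global section of $\mathrm{Sym}^\omega\bigl((\mathcal E^\vee)^{R-1}\bigr)(\lambda)$.

Put $\zeta_j=(\zeta_{ij})_i$. The difference $V_{ij}(\xi+\zeta)-V_{ij}(\xi)$ equals $d\phi_i(\zeta_j)$ plus terms of higher degree or lower weight. Also $V_{ij}(\xi)=0$ for $i\le c$, and only good $\mathbf V^\mu$ occur in $P$. Therefore $\Psi$ is a combination of monomials in the $d\phi_i(\zeta_j)$ whose degrees $\gamma_i$ in $(d\phi_i(\zeta_j))_j$ satisfy
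\begin{equation}\label{gamma}
\sum_i\gamma_i=\omega,\qquad\gamma_i\le(1+\epsilon_1)\rho\ \text{ for all }i,\qquad\gamma_i\ge(1-\epsilon_1)\rho\ \text{ for }i\le c.
\end{equation}
The terms with $\sum_{i>c}\gamma_i$ maximal define a nonzero global section $\Psi'$ of
\[
\mathrm{Sym}^\omega\bigl((\mathcal N^\vee\oplus\mathcal T^\vee)^{R-1}\bigr)(\lambda).
\]

The $d\phi_i$ give bases of the generic fibers of $\mathcal N^\vee$ and $\mathcal T^\vee$. By a unitriangular change in each, we obtain bases adapted to the filtrations by the degrees of the summands. Renumber the $\tau_i$ within each block so that the $i$th basis vector has filtration degree $-\tau_i$. A unitriangular change preserves a lexicographically extreme multidegree of $\Psi'$. So some $\gamma$ satisfying \eqref{gamma} occurs in $\Psi'$ in the new bases. A global section lies in the sum of the summands of nonnegative degree, which is generically spanned by the monomials with $\sum\gamma_i\tau_i\le\lambda$. Hence
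\begin{equation}\label{slope}
\sum_i\gamma_i\tau_i\le\lambda\le\rho\sum_i\tau_i+O(\epsilon_1\rho H).
\end{equation}

For $i>c$ put $\theta_i=\max\{0,1-\gamma_i/\rho\}\in[0,1]$. From \eqref{omega}--\eqref{slope} and $a\ge rQ$,
\[
\sum_{i>c}\theta_i\tau_i\ge-O(\epsilon_1H),\qquad\sum_{i>c}\theta_i\ge\Bigl(r-\frac\epsilon2\Bigr)Q-2c\epsilon_1.
\]
Let $\nu_1=\lfloor\nu/Q\rfloor$. Since $\epsilon_1$ is small and $H\ge B_e$ is large,
\[
\begin{split}
h^0(\mathcal T(\nu_1-1))&=\sum_{i>c}\max\{\tau_i+\nu_1,0\}\ge\sum_{i>c}\theta_i(\tau_i+\nu_1)\\
&\ge r\nu-\frac\epsilon2H-O(\epsilon_1H)-rQ\ge r\nu-\epsilon H.
\end{split}
\]

Return to the indexing $y_{il}$ of Step 1. A section $(v_{il})$ of $\mathcal T(\nu_1-1)$ gives polynomials $v_i=\sum_{l<Q}t^lv_{il}$ of degree at most $b_i+\nu$, and this map is injective. For $G\in\mathcal G_e$, the polynomial expressing $G(y)$ in terms of $y^{[Q]}$ vanishes on $\mathcal Y_e$ by $(*)$. Thus $\nabla G(y)\cdot v=0$, and the lemma follows.
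\end{proof}

\end{document}
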